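\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\ZZ{\mathbb Z}\def\AA{\mathbb A}
\def\Ec{\mathcal E}\def\Hc{\mathcal H}\def\Lc{\mathcal L}\def\Pc{\mathcal P}\def\Wc{\mathcal W}
\def\Br{\operatorname{Br}}\def\Ba{\operatorname{Bar}}\def\Fib{\operatorname{Fib}}
\def\Sym{\operatorname{Sym}}\def\Conf{\operatorname{Conf}}\def\Sp{\operatorname{Sp}}
\def\USp{\operatorname{USp}}\def\GL{\operatorname{GL}}\def\tr{\operatorname{tr}}
\def\Fr{\operatorname{Fr}}\def\Id{\operatorname{Id}}\def\eps{\varepsilon}
\def\pf{\noindent{\sl Proof:} }

\title{Braided bialgebras and $L$-functions of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
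\begin{document}
\maketitle

\begin{abstract}
Andrade, Jung and Shamesaldeen conjectured asymptotic formulas for the moments of quadratic Dirichlet $L$-functions of prime conductor over $\FF_q[t]$. We prove the formula for the $k$th moment, with a power saving, for every $k$ and every odd $q>2^{12(k+2)}$. We also obtain the one-level density of this family for test functions of any fixed Fourier support, once $q$ is large enough.

Both results come from a stability theorem for the cohomology of braid groups. To prove it, we let the operations of a braided bialgebra act on a single braid group representation, as in the description of perverse sheaves on $\Sym^n(\CC)$ by Kapranov and Schechtman.
\end{abstract}

\section{Introduction. The main result}

Throughout, $q$ is an odd prime power and vector spaces are complex. For a partition $\lambda$ we write $\lambda'$ for its transpose, $S_\lambda$ for its Schur functor and $s_\lambda$ for its Schur function.

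\paragraph{$L$-functions of prime conductor.}
Let $n=2g+1$, and let $\Pc_n$ be the set of monic irreducible polynomials of degree $n$ in $\FF_q[t]$. Each $P\in\Pc_n$ gives a quadratic character $\chi_P(f)=\bigl(\frac Pf\bigr)$ and a polynomial
\[
L(u,\chi_P)=\sum_{f\text{ monic}}\chi_P(f)u^{\deg f}=\det(1-u\sqrt q\,\Theta_P).
\]
Here $\Theta_P\in\USp(2g)$ is the normalized Frobenius class of the curve $y^2=P(t)$. The central point is $u=q^{-1/2}$. We are interested in averages over $\Pc_n$ when $q$ is fixed and $n\to\infty$.

\paragraph{The conjectured main term.}
For $x=(x_1,\dots,x_k)$ put $\delta(x)=\prod_{i\le j}(1-x_ix_j)$ and
\begin{equation}\label{eq:euler}
\Ec(x)=\prod_{\varpi}\frac{\delta(x_\varpi)}2\Bigl(\prod_i(1-x_{\varpi,i})^{-1}+\prod_i(1+x_{\varpi,i})^{-1}\Bigr),
\qquad x_{\varpi,i}=(x_i/\sqrt q)^{\deg\varpi}.
\end{equation}
The product is over all monic irreducible $\varpi$ and converges for $|x_i|<q^{1/4}$. For a symmetric function $\Phi$, holomorphic on a polydisc $|x_i|<\rho$ with $\rho>1$, put
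\[
\Wc_n[\Phi](x)=\sum_{\eps\in\{\pm1\}^k}\frac{\Phi(x^\eps)}{\delta(x^\eps)}\prod_i x_i^{(1-\eps_i)g},
\qquad x^\eps=(x_1^{\eps_1},\dots,x_k^{\eps_k}).
\]
Up to a monomial, this is an anti-invariant function divided by the Weyl denominator of $\Sp(2k)$. It is therefore holomorphic for $\rho^{-1}<|x_i|<\rho$.

Following the recipe of \cite{CFKRS}, Andrade, Jung and Shamesaldeen \cite{AJS} conjectured that $\Wc_n[\Ec]$ is the main term of the $k$th moment. Our main result confirms this for large $q$.

\begin{thm}\label{thm:moments}
Let $k\ge1$ and $q>2^{12(k+2)}$. For odd $n$, uniformly in $|x_1|=\dots=|x_k|=1$,
\[
\frac n{q^n}\sum_{P\in\Pc_n}\prod_{i=1}^kL(x_iq^{-1/2},\chi_P)
=\Wc_n[\Ec](x)+O_{k,q}\Bigl(n^{k^2+1}\bigl(2^{k+2}q^{-1/12}\bigr)^n\Bigr).
\]
\end{thm}

At $x=(1,\dots,1)$ the main term is the polynomial in $n$, of degree $k(k+1)/2$, predicted in \cite{AJS}. The same method gives information on the zeros.

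\begin{thm}\label{thm:density}
Let $\alpha>0$ and $q>(22(1+\alpha))^{12}$. For odd $n$, uniformly in $1\le m\le\alpha n$,
\[
\frac n{q^n}\sum_{P\in\Pc_n}\tr\Theta_P^m=\int_{\USp(2g)}\tr\Theta^m\,d\Theta
+O_{\alpha,q}\Bigl(\bigl(22(1+\alpha)q^{-1/12}\bigr)^n\Bigr).
\]
\end{thm}

Thus the one-level density agrees with the Katz--Sarnak prediction when the Fourier transform of the test function is supported in $(-\alpha,\alpha)$. The Weil bound alone gives the support $(-1,1)$.

\paragraph{The simplest examples.}
(1) For $k=1$ we have $\Ec=1$, and the main term at the central point is $g+1$. This case is due to Andrade and Keating \cite{AK}.

\smallskip
(2) For $k=2$ we have $\Ec=1-(x_1x_2)^2/q$, and the main term at the central point is
\[
\frac{(g+1)(g+2)(2g+3)}6-\frac{g(g-1)(2g-1)}{6q}.
\]
The coefficient of $g^3$ was found in \cite{AK}. That of $g^2$ was found by Bui and Florea \cite{BF}, with an error $O(g^{3/2+\eps})$. See \cite{Mac} for recent work on the mixed second moment.

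The results of \cite{AK,BF} do not require $q$ to be large. However, to our knowledge there was no fixed $q$ for which a power saving was known for $k=2$, or an asymptotic formula for any $k\ge3$.

\paragraph{Characters and braid groups.}
Let $\psi_\lambda$ be the character of $\Sp(2g)$ with highest weight $\lambda$, taken to be $0$ if $\lambda$ has more than $g$ rows. Put
\[
T_\lambda(n)=\frac n{q^n}\sum_{P\in\Pc_n}\psi_\lambda(\Theta_P).
\]
Both theorems above are deduced, at the end of \S\ref{sec:frob}, from one estimate.

\begin{thm}\label{thm:char}
For all odd $q$, all odd $n\ge3$ and all partitions $\lambda$,
\[
|T_\lambda(n+2)-T_\lambda(n)|\le5(n+2)\,4^n\,q^{(11-n)/12}\dim S_\lambda(\CC^{n+1}).
\]
\end{thm}

This estimate has a topological source. The braid group $\Br_n$ acts symplectically on the first homology $H_n$ of a hyperelliptic curve with $n$ finite branch points. Let $H_n^\lambda$ be the representation of $\Sp(H_n)$ with character $\psi_\lambda$. Let $\Lambda_n^b$ be the $b$th exterior power of the permutation representation $\CC^n$.

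\begin{thm}\label{thm:stab}
Let $n$ be odd and $6d\le n-11$. For all $\lambda$ and all $b\geq 0$, the stabilization map
\[
H^d(\Br_{n+2};H_{n+2}^\lambda\otimes\Lambda_{n+2}^b)\longrightarrow H^d(\Br_n;H_n^\lambda\otimes\Lambda_n^b),
\]
defined in \S\ref{sec:burau}, is an isomorphism.
\end{thm}

The range depends on neither $\lambda$ nor $b$. Uniformity in $b$ is needed because the characteristic function of the primes involves all $b\le n$.

\paragraph{Discussion and further questions.}
Our results build on three lines of work.

\smallskip
(1) For squarefree conductors and large $q$, all moments were found by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Wang \cite{Wang} extended this to ratios. The case $b=0$ of Theorem \ref{thm:stab}, in a range of slope $1/12$, is proved in \cite{MPPRW} by comparison with arithmetic groups. We do not use that result, but our passage from stability to moments follows the strategy of \cite{BDPW}.

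\smallskip
(2) Ellenberg and Shusterman \cite{ES} and Ma \cite{Ma} use vanishing theorems for braid group homology to study sums over primes. They treat conductors of Galois extensions and Gauss sums. The relation between braid group homology and shuffle algebras goes back to \cite{ETW,KS1}, and Koszul complexes are used in this setting in \cite{EVW,ETW}.

\smallskip
(3) Kapranov and Schechtman \cite{KS2} identify perverse sheaves on one symmetric product $\Sym^n(\CC)$ with representations of the degree $n$ part of the universal graded bialgebra. In particular, the constructions of bialgebra theory make sense for a $\Br_n$-module which is not a tensor power. This idea is our starting point. It lets us take a filtration built from tensor products of modules over a bialgebra and apply it to the single representation $H_n^\lambda\otimes\Lambda_n^b$. We need only the explicit form of the operations, which we recall below.

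\smallskip
We do not expect the exponent $1/12$ to be optimal. We do not treat small $q$, or the ratios conjecture also stated in \cite{AJS}.

\paragraph{Outline of the paper.}
In \S\ref{sec:bialg} we show that, under a Koszul hypothesis, stability of cohomology follows from stability of the invariants of large braid subgroups. In \S\ref{sec:burau} we check both conditions for our coefficients and obtain Theorem \ref{thm:stab}. In \S\ref{sec:frob} we show that stabilization commutes with Frobenius and derive the arithmetic theorems.

\section{Graded bialgebras and cohomology of braid groups}\label{sec:bialg}

\paragraph{The shuffle algebra.}
In this section $n$ has either parity. Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators of $\Br_n$. For a $\Br_n$-module $M$ and $I\subset\{1,\dots,n-1\}$, let $M^I$ be the subspace fixed by all $\sigma_i$ with $i\in I$. Put $M^{(p)}=M^{\{1,\dots,p-1\}}$. This is the space of invariants of the braid group on the first $p$ strands.

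Let $(V,c)$ be a finite-dimensional braided vector space. Thus $\sigma_i$ acts on $V^{\otimes n}$ by $c$ in positions $i,i+1$. We form bialgebras with respect to the braiding $R=-c$. They live in an abelian braided category containing $V$, for instance that of comodules over the FRT bialgebra of $R$.

The {\em shuffle algebra} is the graded bialgebra $A=\bigoplus_nV^{\otimes n}$. Its comultiplication $\Delta$ is deconcatenation. Its multiplication $A_p\otimes A_{p'}\to A_{p+p'}$ is the sum of the positive braid lifts of the $(p,p')$-shuffles, acting through $R$. We call the grading of $A$ the {\em length}. In a chain complex of graded spaces, the {\em codegree} is the length minus the homological degree, and $H^d$ denotes homology in codegree $d$.

For a complex $N$ of graded left $A$-modules, let
\[
\Ba(N)=\bigoplus_{s\ge0}A_+^{\otimes s}\otimes N
\]
be the bar complex computing $\operatorname{Tor}^A(\CC,N)$. Since $A$ is a bialgebra, a tensor product of $A$-modules is an $A$-module, by means of $\Delta$ and $R$.

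\paragraph{Evaluation on a single module.}
The complexes $N$ and $\Ba(N)$ used below have a common form. In length $n$ they are finite direct sums of spaces $(V^{\otimes n})^I$. The components of their differentials and structure maps are given by fixed elements of $\CC[\Br_n]$.

If $M$ is a direct summand of the $\Br_n$-module $V^{\otimes n}$, we can therefore replace each $(V^{\otimes n})^I$ by $M^I$. We call the result the {\em evaluation} at $M$, and write $\Ba(N)(M)$, and so on. It is a direct summand of the original complex. Hence exact sequences, quasi-isomorphisms and vanishing of homology all pass to evaluations.

The complex $\Ba(\CC)(M)$ has one copy of $M$ for each ordered partition of $n$. It is the Fuks--Salvetti cochain complex of $\Br_n$, so
\begin{equation}\label{eq:salvetti}
H^d\bigl(\Ba(\CC)(M)\bigr)=H^d(\Br_n;M);
\end{equation}
see \cite{DS}, and \cite{ETW,KS1} for the formulation in terms of $A$. In the language of \cite{KS2}, we are evaluating the bialgebra operations on the perverse sheaf $Rj_*M[n]$, where $j$ is the inclusion of the configuration space into $\Sym^n(\CC)$.

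Embed $\Br_n$ in $\Br_{n+2}$ using the last $n$ strands. Let $M'$ be a direct summand of $V^{\otimes(n+2)}$, and let $\phi:M'\to M$ be $\Br_n$-equivariant. In $\Ba(N)(M')$, the summands that do not begin with two bar factors of length $1$ form a subcomplex. Dividing by it and applying $\phi$ gives a chain map
\begin{equation}\label{eq:compare}
\phi_N:\Ba(N)(M')\longrightarrow\Ba(N)(M).
\end{equation}
It preserves codegree and is natural in $N$. The Salvetti complex of $\Br_n$ is a subcomplex of that of $\Br_{n+2}$. Therefore $\phi_\CC$ induces restriction to $\Br_n$, followed by $\phi$.

\paragraph{The Koszul complex.}
Put $C_p=(V^{\otimes p})^{(p)}$ and $C=\bigoplus_pC_p$, with $C_p$ in homological degree $p$. The subspace $C_2=\ker(1+R)$ consists of primitive elements of the tensor bialgebra $T(V)$. Hence $B=T(V)/(C_2)$ is a graded bialgebra. The identity of $V$ extends to a bialgebra map $B\to A$, which is injective in lengths $\le2$.

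\begin{Defi}
We say that $V$ is {\em Koszul} if the quadratic algebra $B$ is Koszul.
\end{Defi}

Let $K=A\otimes C$ be the complex of free left $A$-modules with differential
\[
a\otimes v_1\cdots v_p\longmapsto av_1\otimes v_2\cdots v_p.
\]
Let $\bar K$ be the kernel of the augmentation $K\to\CC$. Let $Q$ be $\bar K$ with homological degrees raised by $1$.

\begin{prop}\label{prop:slope}
Suppose $V$ is Koszul. For each $r\ge0$, the homology of $Q^{\otimes r}$ in length $m$ lies in codegrees $\ge m/3$.
\end{prop}

\pf Let $B'\subset A$ be the image of $B$, and let $\pi:B\to B'$ be the projection. The first two steps are the freeness arguments of Milnor and Moore \cite{MM}.

\smallskip\noindent\underline{\sl Step 1.}
We show that $A$ is a free right $B'$-module. Let $\gamma:A\to D=A/AB'_+$ be the projection, and let $s$ be a graded linear section. The map $D\otimes B'\to A$, $x\otimes b\mapsto s(x)b$, is onto by induction on length.

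The map $\theta=(\gamma\otimes\Id)\Delta$ satisfies $\theta(ab)=\theta(a)(1\otimes b)$ for $b\in B'$, because $\Delta b\in1\otimes b+B'_+\otimes B'$. So $\theta(s(x)b)$ equals $x\otimes b$ plus terms whose first factor is shorter. This proves injectivity.

\smallskip\noindent\underline{\sl Step 2.}
Put $\eta=(\Id\otimes\pi)\Delta$ and $Z=\{z\in B:\eta(z)=z\otimes1\}$. This is a subalgebra, and $Z_+\subset\ker\pi$. In particular $Z_1=Z_2=0$.

Let $s'$ be a graded linear section of $\pi$. Then $\eta(zs'(x))$ equals $z\otimes x$ plus terms whose second factor is shorter. So the map $Z\otimes B'\to B$, $z\otimes x\mapsto zs'(x)$, is injective.

Conversely, choose a graded linear retraction $\tau:B\to Z$. The kernel of $(\tau\otimes\Id)\eta:B\to Z\otimes B'$ is a graded $B'$-subcomodule meeting $Z$ trivially. It is zero, since an element of minimal length in a subcomodule lies in $Z$.

Comparing dimensions, we see that $Z\otimes B'\to B$ is bijective. Thus $B$ is a free left $Z$-module, and $B'=\CC\otimes_ZB$.

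\smallskip\noindent\underline{\sl Step 3.}
As $B$ is Koszul, $B\otimes C$ is a free resolution of $\CC$. Therefore
\[
H_p(K)=\operatorname{Tor}^B_p(A,\CC)\simeq D\otimes\operatorname{Tor}^B_p(B',\CC)\simeq D\otimes\operatorname{Tor}^Z_p(\CC,\CC).
\]
The last factor lies in lengths $\ge3p$, by the bar complex of $Z$. Also $D_1=0$. So a nonzero class in $H_p(\bar K)$ has length $m\ge\max(2,3p)$, which implies $p+1\le2m/3$. This is the assertion for $r=1$. The K\"unneth formula gives it for all $r$. \qed

\paragraph{From invariants to cohomology.}

\begin{thm}\label{thm:criterion}
Let $V$ be Koszul, let $\phi:M'\to M$ be as above, and let $0\le m_0\le n$. Suppose that $\phi:M'^{(p+2)}\to M^{(p)}$ is bijective for $n-m_0\le p\le n$. Then
\[
H^d(\Br_{n+2};M')\longrightarrow H^d(\Br_n;M)
\]
is bijective for $3d+3\le m_0$.
\end{thm}

\pf Let $\Fib(N)$ be the mapping fibre of \eqref{eq:compare}. It suffices to show that $H^d\Fib(\CC)=0$ whenever $3d\le m_0$. Fix such a $d$.

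\smallskip\noindent\underline{\sl Step 1.}
Tensoring $0\to\bar K\to K\to\CC\to0$ with $Q^{\otimes r}$ gives an exact sequence
\[
H^d\Fib(K\otimes Q^{\otimes r})\longrightarrow H^d\Fib(Q^{\otimes r})\longrightarrow H^d\Fib(Q^{\otimes(r+1)}).
\]
Since $Q^{\otimes r}$ lies in lengths $\ge r$, we have $\Fib(Q^{\otimes r})=0$ for $r>n+2$. So it is enough to prove that $H^d\Fib(K\otimes N)=0$ for $N=Q^{\otimes r}$ and every $r\geq 0$.

\smallskip\noindent\underline{\sl Step 2.}
Filter $N$ by the submodules $N_{\ge m}$ of elements of length at least $m$. On the graded piece $K\otimes N_m$, the algebra $A$ acts through the first factor alone. The corresponding piece of $\Ba(K\otimes N)$ is therefore $\Ba(K)\otimes N_m$.

As $K$ consists of free modules, $\Ba(K)\to\CC\otimes_AK=C$ is a quasi-isomorphism. It has the section
\[
v_1\cdots v_p\longmapsto\sum_{i=0}^p[v_1|\cdots|v_i]\otimes(1\otimes v_{i+1}\cdots v_p).
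\]
This is a chain map: the inner bar differentials vanish on $C_p$, and the remaining terms cancel in pairs. It is also compatible with removing the first two bar factors.

Put $p=n-m$. The $m$th graded piece of $\phi_{K\otimes N}$ is thus quasi-isomorphic to the map
\begin{equation}\label{eq:piece}
(C_{p+2}\otimes N_m)(M')\longrightarrow(C_p\otimes N_m)(M)
\end{equation}
induced by $\phi$, where $C_p=0$ for $p<0$.

\smallskip\noindent\underline{\sl Step 3.}
The terms of the two complexes in \eqref{eq:piece} are the subspaces of $M'^{(p+2)}$ and $M^{(p)}$ fixed by the same generators on the last $m$ strands. So for $m\le m_0$ the map is an isomorphism of complexes.

For $m>m_0$, both complexes have homology only in codegrees $\ge m/3>d$. This follows from Proposition \ref{prop:slope}, because $C$ has codegree $0$. In both cases the fibre of \eqref{eq:piece} has no homology in codegree $d$. \qed

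\section{The Burau representation and its invariants}\label{sec:burau}

\paragraph{A Koszul braiding.}
Let $U_n$ be the unreduced Burau representation at $-1$. It has a basis $e_1,\dots,e_n$. Putting $v_i=e_i-e_{i+1}$, we have
\[
\sigma_i=1+N_i,\qquad N_i\Bigl(\sum_j a_je_j\Bigr)=(a_i+a_{i+1})v_i,\qquad N_i^2=0.
\]
Since $\sigma_i$ affects only $e_i$ and $e_{i+1}$, the space $V_0=\Lambda(\CC^k)$ has a braiding for which $V_0^{\otimes n}=\Lambda(U_n\otimes\CC^k)$. Similarly, $V_1=\Lambda(\CC)$ with the signed flip satisfies $V_1^{\otimes n}=\bigoplus_b\Lambda_n^b$.

\begin{prop}\label{prop:koszul}
For every $k$, the braided vector space $V_0\otimes V_1$ is Koszul.
\end{prop}

\pf We use two standard criteria \cite[Ch.~2]{PP}. A braided vector space $V$ is Koszul if and only if either of the following holds for $W=V^{\otimes n}$ and all $n$.
\begin{itemize}
\item[(i)] There is an {\em adapted basis} of $W$, meaning that each $W^{\{i\}}$ is spanned by part of it.
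\item[(ii)] The complex $\cdots\to\bigoplus_{|I|=2}W^I\to\bigoplus_{|I|=1}W^I\to W$, formed from the inclusions with alternating signs, is exact except at $W$.
\end{itemize}

\noindent\underline{\sl Step 1.}
Every irreducible polynomial representation of $\GL(U_n)$ contains a nonzero $\Br_n$-invariant vector. Indeed, put
\[
w=\sum_j(-1)^je_j,\qquad\Omega=\sum_{i<j}(-1)^{i+j}e_i\wedge e_j.
\]
Then $N_iw=0$. The contraction of $\Omega$ with the functional $a_i+a_{i+1}$ is $v_i$, so $N_i\Omega=v_i\wedge v_i=0$.

For $j\le n$, take $\Omega^h$ if $j=2h$ and $w\wedge\Omega^h$ if $j=2h+1$. This is an invariant in $\Lambda^jU_n$. Its coefficient at $e_1\wedge\dots\wedge e_j$ is $\pm h!$, because the Pfaffian with all upper entries $1$ equals $1$. Cartan products of these vectors are nonzero and give the required invariants.

\smallskip\noindent\underline{\sl Step 2.}
We check (ii) for $W=V_0^{\otimes n}$, which is a polynomial representation of $\GL(U_n)$. The space $W^I$ is the common kernel of the Lie algebra elements $N_i$, $i\in I$. Let $X_i$ be the simple root vector $e_{i+1}\mapsto e_i$, and let $W_I$ be the common kernel of the $X_i$, $i\in I$.

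Grade $W$ by giving $e_j$ degree $-j$. The component of $N_i$ of highest degree is $X_i$. So, for the filtration by degree, $\operatorname{gr}W^I\subset W_I$.

On the other hand, $\dim W_I$ is the number of irreducible constituents of $W$ under the Levi subgroup defined by $I$. By Step 1, applied to each block of this subgroup, every constituent meets $W^I$ nontrivially. Hence $\dim W^I\ge\dim W_I$, and $\operatorname{gr}W^I=W_I$.

The dual canonical basis is adapted to all the kernels $\ker X_i$ simultaneously \cite{Lu}. So the complex formed from the $W_I$ is exact except at $W$. It is the associated graded of the complex in (ii). Therefore $V_0$ is Koszul.

\smallskip\noindent\underline{\sl Step 3.}
The space $V_1$ is Koszul, as its quadratic algebra is the exterior algebra of a superspace. The generator $\sigma_i$ is unipotent on $V_0^{\otimes n}$ and is an involution on $V_1^{\otimes n}$. By Jordan decomposition, its fixed space in the tensor product is the tensor product of its fixed spaces. Hence the product of two adapted bases is adapted. \qed

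\paragraph{Symplectic representations.}
Now let $n=2g+1$. The span $H_n$ of $v_1,\dots,v_{n-1}$ carries a nondegenerate alternating form with $\langle v_i,v_{i+1}\rangle=1$ and $\langle v_i,v_j\rangle=0$ for $|i-j|>1$. We have $\sigma_ix=x+\langle v_i,x\rangle v_i$ on $H_n$, and $U_n=H_n\oplus\CC w$.

Let $\omega\in H_n^{\otimes2}$ be the tensor dual to the form. Let $J\subset H_n^{\otimes r}$ be spanned by the tensors containing $\omega$ in some pair of positions. For $|\lambda|=r$, Weyl's construction identifies $H_n^\lambda$ with the image of the Young symmetrizer of $\lambda$ on $H_n^{\otimes r}/J$ \cite[\S17.3]{FH}.

In particular, $H_n^\lambda$ is a direct summand of $S_\lambda(H_n)$, and hence of $S_\lambda(U_n)$. By the Cauchy formula, $H_n^\lambda\otimes\Lambda_n^b$ is a direct summand of $(V_0\otimes V_1)^{\otimes n}$ as soon as $k\ge\lambda_1$.

Let $F_p\subset H_n$ be the orthogonal of $v_1,\dots,v_{p-1}$. It has dimension $n-p$.

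\begin{lem}\label{lem:inv}
If $0\le n-p\le g-2$, then $F_p^{\otimes r}\to(H_n^{\otimes r}/J)^{(p)}$ is bijective for every $r$.
\end{lem}

\pf First observe that
\begin{equation}\label{eq:inj}
F^{\otimes r}\cap J=0\quad\text{for every subspace $F\subset H_n$ with $\dim F\le g$.}
\end{equation}
To see this, choose a Lagrangian $\Pi$ with $\Pi\cap F=0$. The tensors in $\Pi^{\otimes r}$ are orthogonal to $J$ and separate the elements of $F^{\otimes r}$. This proves \eqref{eq:inj}, and with it injectivity.

Suppose $p$ is odd. Then $H_n=G\oplus F_p$, where $G$ is the span of $v_1,\dots,v_{p-1}$. The group $\Br_p$ is Zariski dense in $\Sp(G)$, because iterated brackets of the $v_i^2$ produce all $v_iv_j$ in $\Sym^2G=\mathfrak{sp}(G)$. By the first fundamental theorem, the invariants in $H_n^{\otimes r}$ are spanned by products of copies of $\omega_G$ and vectors of $F_p$. Modulo $J$ we may replace $\omega_G$ by $\omega_G-\omega\in F_p^{\otimes2}$. Since $\Sp(G)$ is reductive, surjectivity follows.

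Suppose $p$ is even; then $p\ge4$. The preceding paragraph did not use the bound on $n-p$. So an invariant class is represented by some $\xi\in F_{p-1}^{\otimes r}$. Put $v=v_{p-1}$, which does not lie in $F_{p-1}$. Invariance gives
\[
N_{p-1}\xi\in J\cap(F_{p-1}\oplus\CC v)^{\otimes r}.
\]
This intersection is zero by \eqref{eq:inj}, as $n-p+2\le g$. The $r$ terms of $N_{p-1}\xi$ have $v$ in different positions, so each of them vanishes. Thus $\xi$ is killed by $\langle v,\cdot\rangle$ in every position, which means that $\xi\in F_p^{\otimes r}$. \qed

\paragraph{Proof of Theorem \ref{thm:stab}.}
Identify $H_n$ with the span of $v_3,\dots,v_{n+1}$ in $H_{n+2}$. The orthogonal projection $H_{n+2}\to H_n$ is $\Br_n$-equivariant and sends $\omega$ to $\omega$. So it induces a map $H_{n+2}^\lambda\to H_n^\lambda$. Forgetting the first two coordinates gives a map $\Lambda_{n+2}^b\to\Lambda_n^b$. Let $\phi$ be the tensor product of these two maps. The {\em stabilization map} is restriction to $\Br_n$ followed by $\phi$.

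We may assume $n\ge11$. We apply Theorem \ref{thm:criterion} to $V_0\otimes V_1$, with $k\ge\lambda_1$ and $m_0=g-2$. By the Jordan decomposition argument above, its hypothesis can be checked on the two tensor factors separately. Let $n-m_0\le p\le n$.

The projection takes $F_{p+2}\subset H_{n+2}$ into $F_p\subset H_n$. A vector in the kernel of this map is orthogonal to all the $v_i$, and so is zero. Both spaces have dimension $n-p$, so the map is bijective. By Lemma \ref{lem:inv}, so is $(H_{n+2}^\lambda)^{(p+2)}\to(H_n^\lambda)^{(p)}$.

The positive exterior powers of the reflection representation of a symmetric group have no invariants. Hence $(\Lambda_n^b)^{(p)}=\Lambda^b\bigl((\CC^n)^{(p)}\bigr)$. The map $(\CC^{n+2})^{(p+2)}\to(\CC^n)^{(p)}$ is bijective, which settles the second factor.

Finally, the condition $3d+3\le g-2$ is the same as $6d\le n-11$. \qed

\section{Traces of Frobenius}\label{sec:frob}

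\paragraph{The sheaves.}
Choose a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\CC$. Let $\Conf_n$ be the scheme over $\ZZ[1/2\ell]$ of monic squarefree polynomials $f$ of odd degree $n$. The first cohomology of the smooth projective curve $y^2=f(t)$ defines a lisse sheaf $\Hc_n$ on it. Over $\CC$, the Picard--Lefschetz formula identifies its monodromy with $H_n$. The vector $v_i$ is the cycle above the segment joining the $i$th and $(i+1)$st roots.

Weyl's construction gives a direct summand $\Hc_n^\lambda$ of $\Hc_n^{\otimes|\lambda|}$. Over $\FF_q$ we rescale its Frobenius by $q^{-|\lambda|/2}$, which makes it self-dual and pure of weight $0$. The permutations of the roots make $\Lambda_n^b$ a lisse sheaf as well. Cohomology will mean that of a geometric fibre, and $\Fr$ is the geometric Frobenius.

We use the following standard comparison. Let $j:Y\to\AA^N$ be the complement of some of the hyperplanes $z_i=z_{i'}$. Blowing up their intersections gives a smooth model of $\AA^N$, and a smooth compactification, in which the complement of $Y$ has normal crossings relative to the base \cite{DP}. A lisse sheaf on $Y$ over $\ZZ[1/2\ell]$ is tame along this divisor. Consequently $Rj_*$ commutes with base change, and specialization identifies the cohomology of $Y$ over $\overline\FF_q$ with that over $\CC$; cf.\ \cite[Prop.~7.7]{EVW}. Ordering the roots and taking invariants gives the same identification for $\Conf_n$.

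\paragraph{Stabilization as passage to a stalk.}

\begin{prop}\label{prop:equiv}
Under these identifications, the stabilization map
\[
H^d(\Conf_{n+2};\Hc_{n+2}^\lambda\otimes\Lambda_{n+2}^b)\longrightarrow H^d(\Conf_n;\Hc_n^\lambda\otimes\Lambda_n^b)
\]
commutes with $\Fr$.
\end{prop}

\pf Put $r=|\lambda|$. The split surjections $\Hc_n^{\otimes r}\to\Hc_n^\lambda$ induce surjections on cohomology. These commute with stabilization and, up to the common rescaling, with $\Fr$. So it suffices to treat $\Hc_n^{\otimes r}$ in place of $\Hc_n^\lambda$.

Let $Y_n\subset\AA^{n+r}$ consist of the points $(z_1,\dots,z_n;t_1,\dots,t_r)$ for which the $z_i$ are distinct and differ from all the $t_h$. Let $\Lc_n$ be the quadratic Kummer sheaf of $\prod_{i,h}(t_h-z_i)$ on $Y_n$. As $n$ is odd, the Kummer sheaf of $f(t)$ is ramified at all roots of $f$ and at infinity. Its cohomology on the punctured line is therefore the fibre of $\Hc_n$, placed in degree $1$. The K\"unneth formula and the Leray spectral sequence give
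\begin{equation}\label{eq:leray}
H^d(\Conf_n;\Hc_n^{\otimes r}\otimes\Lambda_n^b)=\bigl(H^{d+r}(Y_n;\Lc_n)\otimes\Lambda_n^b\bigr)^{\mathfrak S_n}.
\end{equation}

Let $j:Y_{n+2}\to\AA^{n+2+r}$ be the inclusion. Let $o$ be the rational point with $z_1=z_2=-1$ and all other coordinates $0$. Near $o$, the open set $Y_{n+2}$ coincides with $Y'\times Y_n$, where $Y'=\{z_1\ne z_2\}\subset\AA^2$. There $\Lc_{n+2}$ differs from $\Lc_n$ by the Kummer sheaf of $\prod_h(t_h-z_1)(t_h-z_2)$, which is a unit with value $1$ at $o$.

Both $Y'$ and $Y_n$ are cones centred at the projections of $o$. The sheaf $\Lc_n$ is equivariant for the square of the scaling action. By the contraction lemma \cite{Spr}, the stalk of a direct image at the vertex of such a cone equals its global cohomology. The K\"unneth formula now gives
\[
(Rj_*\Lc_{n+2})_o\simeq R\Gamma(Y')\otimes R\Gamma(Y_n;\Lc_n).
\]
Restrict global cohomology to this stalk and project to $H^0(Y')$. The result is an $\mathfrak S_n$-equivariant map
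\[
H^*(Y_{n+2};\Lc_{n+2})\longrightarrow H^*(Y_n;\Lc_n).
\]
By construction it commutes with $\Fr$ and with specialization. Tensoring it with $\Lambda_{n+2}^b\to\Lambda_n^b$ gives a map between the groups \eqref{eq:leray}.

Over $\CC$, this map is restriction to the configurations in which $z_1,z_2$ are fixed near $-1$ and all other coordinates lie in a small disc about $0$. On fundamental groups it corresponds to $\Br_n\subset\Br_{n+2}$. On coefficients it restricts $H^1$ of the curve to the part of the curve above the disc. Under Poincar\'e duality, this is the orthogonal projection onto the span of $v_3,\dots,v_{n+1}$. So our map is the stabilization map. \qed

\paragraph{Proof of Theorem \ref{thm:char}.}
For a permutation $\sigma$ with cycle lengths $n_i$ we have $\det(1-z\sigma\mid\CC^n)=\prod_i(1-z^{n_i})$. Differentiate at $z=1$. We find that $\sum_b(-1)^{b+1}b\tr(\sigma\mid\Lambda_n^b)$ equals $n$ if $\sigma$ is an $n$-cycle, and $0$ otherwise. The trace formula and Poincar\'e duality therefore give
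\[
T_\lambda(n)=\sum_{b,d}(-1)^{b+d+1}\,b\,\tr\bigl(\Fr^{-1}\mid H^d(\Conf_n;\Hc_n^\lambda\otimes\Lambda_n^b)\bigr).
\]
By Theorem \ref{thm:stab} and Proposition \ref{prop:equiv}, the terms with $6d\le n-11$ cancel in $T_\lambda(n+2)-T_\lambda(n)$. By Deligne \cite{De}, the eigenvalues in the other terms have absolute value at most $q^{-d/2}\le q^{(11-n)/12}$.

By \eqref{eq:salvetti}, the total dimension of $H^*(\Br_n;M)$ is at most $2^{n-1}\dim M$. Both $H_n^\lambda$ and $H_{n+2}^\lambda$ have dimension at most $\dim S_\lambda(\CC^{n+1})$. It remains to note that
\[
\sum_bb\Bigl(2^{n+1}\binom{n+2}b+2^{n-1}\binom nb\Bigr)=(n+2)4^{n+1}+n4^{n-1}\le5(n+2)4^n.
\]
This proves the theorem. \qed

\paragraph{The limiting values.}
Define a symmetric polynomial in $x_1,\dots,x_k$ by
\[
\Phi_n(x)=\sum_\lambda(-1)^{|\lambda|}T_\lambda(n)\,s_{\lambda'}(x).
\]

\begin{prop}\label{prop:limit}
(a) The left side of the formula in Theorem \ref{thm:moments} equals $\Wc_n[\Phi_n](x)$.

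(b) The limits $T_\lambda(\infty)$, taken over odd $n$, exist. As formal power series,
\[
\sum_\lambda(-1)^{|\lambda|}T_\lambda(\infty)s_{\lambda'}(x)=\Ec(x).
\]

(c) We have $T_\emptyset(\infty)=1$, and $T_\lambda(\infty)=0$ for every nonempty hook $\lambda$.
\end{prop}

\pf (a) The symplectic dual Cauchy identity \cite{BG} states that
\[
\prod_{i=1}^k\det(1-x_i\Theta)=(x_1\cdots x_k)^g\sum_{\lambda\subset(k^g)}(-1)^{|\lambda|}\psi_\lambda(\Theta)\operatorname{sp}_{\tilde\lambda}(x).
\]
Here $\operatorname{sp}_{\tilde\lambda}$ is the character of $\Sp(2k)$ with highest weight $(g-\lambda'_k,\dots,g-\lambda'_1)$. In the Weyl character formula, sum first over permutations and then over sign changes. This gives $(x_1\cdots x_k)^g\operatorname{sp}_{\tilde\lambda}=\Wc_n[s_{\lambda'}]$. Now sum over $P$.

\smallskip
(b) Littlewood's identity \cite{KT} gives, modulo terms of degree greater than $g$ in $x$,
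\[
\sum_\lambda(-1)^{|\lambda|}\psi_\lambda(\Theta)s_{\lambda'}(x)\equiv\delta(x)\prod_i\det(1-x_i\Theta).
\]
For fixed monic $f$, the Weil bound shows that $nq^{-n}\sum_P\chi_P(f)$ tends to $1$ if $f$ is a square and to $0$ otherwise. So the coefficients of $\Phi_n$ converge to those of
\[
\delta(x)\sum_{f_1\cdots f_k\text{ a square}}\ \prod_i(x_i/\sqrt q)^{\deg f_i}.
\]
This equals $\Ec(x)$, because $\delta(x)=\prod_\varpi\delta(x_\varpi)$. As $k$ is arbitrary, all $\lambda$ are covered.

\smallskip
(c) Regard (b) as an identity of symmetric functions, and specialize the $j$th power sum to $x^j-y^j$. The Schur functions of hooks and of $\emptyset$ become linearly independent polynomials, and all the others become $0$. With $X=(x/\sqrt q)^{\deg\varpi}$ and $Y=(y/\sqrt q)^{\deg\varpi}$, the factor of \eqref{eq:euler} at $\varpi$ becomes
\[
\frac{1-X^2}{1-XY}\cdot\frac12\Bigl(\frac{1-Y}{1-X}+\frac{1+Y}{1+X}\Bigr)=1.
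\]
Comparing coefficients proves (c). \qed

\paragraph{Proof of Theorem \ref{thm:density}.}
The Weyl denominator of $\Sp(2g)$ is the alternant with exponents $g,\dots,1$. Its product with $\tr\Theta^m$ is the sum of the $2g$ alternants obtained by changing one exponent by $\pm m$. So $\tr\Theta^m$ is a signed sum of at most $2g$ characters $\psi_\lambda$, where each $\lambda$ is empty or a hook with $\lambda_1\le m$. The coefficient of $\psi_\emptyset$ is the Haar integral of $\tr\Theta^m$.

A hook Schur functor embeds in the tensor product of a symmetric and an exterior power. So for these $\lambda$ and all $\nu\ge n$,
\[
\dim S_\lambda(\CC^{\nu+1})\le2^{\nu+1}\binom{m+\nu}\nu\le2\bigl(2e(1+\alpha)\bigr)^\nu.
\]
Summing the bound of Theorem \ref{thm:char} over odd $\nu\ge n$, we get
\[
T_\lambda(n)-T_\lambda(\infty)\ll_{\alpha,q}n\bigl(8e(1+\alpha)q^{-1/12}\bigr)^n.
\]
Since $8e<22$, the theorem follows from Proposition \ref{prop:limit}(c). \qed

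\paragraph{Proof of Theorem \ref{thm:moments}.}
Put $\vartheta=2^{k+2}q^{-1/12}<1$ and $\rho=e^{k/n}$. We may assume that $n$ is large in terms of $k$ and $q$. Then $\rho<q^{1/4}$, and $4(1+\rho)^kq^{-1/12}\le(1+\vartheta)/2$.

The dual Cauchy identity gives
\[
\sum_\lambda\dim S_\lambda(\CC^{\nu+1})\,s_{\lambda'}(\rho,\dots,\rho)=(1+\rho)^{k(\nu+1)}.
\]
So Theorem \ref{thm:char} yields, on the polydisc $|x_i|\le\rho$,
\[
|\Phi_{\nu+2}-\Phi_\nu|\le5(\nu+2)4^\nu q^{(11-\nu)/12}(1+\rho)^{k(\nu+1)}.
\]
Hence the $\Phi_\nu$ converge uniformly there. By Proposition \ref{prop:limit}(b), their limit is $\Ec$. Sum over odd $\nu\ge n$ and use $((1+\rho)/2)^{kn}\le e^{k^2}$. This gives
\[
\sup_{|x_i|\le\rho}|\Phi_n-\Ec|\ll_{k,q}n\vartheta^n.
\]

By Proposition \ref{prop:limit}(a), the error in the theorem is $\Wc_n[\Phi_n-\Ec]$. This function is holomorphic on the product of the annuli $e^{-j/n}\le|x_j|\le e^{j/n}$, $j=1,\dots,k$. Its maximum modulus is attained at a point where $|x_j|=e^{\pm j/n}$ for every $j$.

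At such a point each factor of $\delta(x^\eps)$ has modulus $\gg1/n$, and the monomials $\prod_jx_j^{(1-\eps_j)g}$ are $O_k(1)$. Therefore
\[
\Wc_n[\Phi_n-\Ec](x)\ll_{k,q}n^{k(k+1)/2+1}\vartheta^n\qquad\text{for }|x_1|=\dots=|x_k|=1.
\]
As $k(k+1)/2\le k^2$, this is the required estimate. \qed

\end{document}
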